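\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newcommand{\sm}{\setminus}

\begin{document}
\title[A Chv\'atal--Erd\H{o}s type result for digraphs]{A Chv\'atal--Erd\H{o}s type result on Hamilton cycles in digraphs and oriented graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every digraph $G$ on $n$ vertices with strong connectivity at least $C\alpha(G)(\log n)^4$ has a Hamilton cycle. Here $C$ is an absolute constant and $\alpha(G)$ is the size of a largest vertex set spanning no edge. Apart from the factor $C(\log n)^4$ this is best possible, even for oriented graphs. We also prove that connectivity $C\alpha(G)^2$ suffices for all $n$. This answers a question discussed by Jackson and Ordaz and restated by K\"uhn and Osthus.
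\end{abstract}
\maketitle

\section{Introduction}

A digraph $G$ is \emph{$k$-connected} if it has more than $k$ vertices and stays strongly connected after the deletion of any set of fewer than $k$ vertices. The largest such $k$ is denoted by $\kappa(G)$. The \emph{independence number} $\alpha(G)$ is the size of a largest vertex set spanning no edge. An \emph{oriented graph} is a digraph without $2$-cycles. Paths and cycles are directed unless we say otherwise.

Two basic sufficient conditions for a Hamilton cycle in an undirected graph are Dirac's minimum degree condition and the condition $\kappa\ge\alpha$ of Chv\'atal and Erd\H{o}s~\cite{CE}. The directed versions of the first are well understood. Ghouila-Houri~\cite{GH} dealt with digraphs. Kelly, K\"uhn and Osthus~\cite{KellyKO} showed that in an oriented graph on $n$ vertices it is enough that all in- and outdegrees are at least $(3/8+o(1))n$, and Keevash, K\"uhn and Osthus~\cite{KeevashKO} found the exact bound for large $n$. For the second condition, even the qualitative problem has remained open. It is discussed by Jackson and Ordaz~\cite{JO} and is posed in the following form in the survey of K\"uhn and Osthus~\cite{KO}, who also raise it separately for oriented graphs.

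\begin{question}\label{q}
Is there a function $f_0$ such that every digraph $G$ with $\alpha(G)\le a$ and $\kappa(G)\ge f_0(a)$ has a Hamilton cycle?
\end{question}

The case $a=1$ is Camion's theorem~\cite{Camion}. Chen and Manalastas~\cite{CM} proved that strongly connected digraphs with $\alpha\le2$ have a Hamilton path. Bessy and Thomass\'e~\cite{BT} proved that the vertices of any strongly connected digraph can be covered by $\alpha$ cycles, which may intersect.

More is known if $\alpha(G)$ is replaced by the size $\alpha_2(G)$ of a largest set spanning no $2$-cycle. For $\alpha_2(G)\le a$, Jackson~\cite{Jackson} showed that connectivity $2^a(a+2)!$ forces a Hamilton cycle. Recently Ai and Shi~\cite{AS} reduced this to $O(a^2)$, and Li and Ning~\cite{LN} to $O(a(\log a)^4/(\log\log a)^2)$. These results rely on the undirected graph formed by the $2$-cycles. They say nothing about oriented graphs, where $\alpha_2(G)$ is the number of vertices.

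Our main result is that the Chv\'atal--Erd\H{o}s theorem holds for all digraphs, with the parameter $\alpha$, up to a polylogarithmic factor.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that every digraph $G$ on $n\ge3$ vertices with $\kappa(G)\ge C\alpha(G)(\log n)^4$ has a Hamilton cycle.
\end{theorem}

One cannot hope for less than $\kappa(G)\ge\alpha(G)$, even in oriented graphs (see Proposition~\ref{prop:ex}). Our second result has no dependence on $n$, and so answers Question~\ref{q} with $f_0(a)=O(a^2)$.

\begin{theorem}\label{thm:quad}
There is a constant $C$ such that every digraph $G$ with $\kappa(G)\ge C\alpha(G)^2$ has a Hamilton cycle.
\end{theorem}

Both theorems fall short of a linear bound. We do not know whether $f_0(a)=O(a)$. The two results have the following joint consequence.

\begin{corollary}\label{cor:conn}
There is a constant $C$ such that if $G$ has $n\ge3$ vertices and $\kappa(G)\ge C\alpha(G)\min\{\alpha(G),(\log n)^4\}$, then $G$ has a Hamilton path from any vertex $s$ to any other vertex $t$.
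\end{corollary}

To see this, replace $s$ and $t$ by a single vertex with the outneighbours of $s$ and the inneighbours of $t$. This raises $\alpha$ by at most one and lowers $\kappa$ by at most two. A Hamilton cycle of the new digraph gives the required path.

Section~\ref{sec:not} contains notation and the extremal example, and Section~\ref{sec:tools} contains standard tools and an outline of the argument. In Section~\ref{sec:merge} we show how to join a family of paths into one cycle. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main} and Theorem~\ref{thm:quad} in Section~\ref{sec:quad}.

\section{Notation and the extremal example}\label{sec:not}

Digraphs are finite, have no loops, and have at most one edge $xy$ from $x$ to $y$. We call $x$ the \emph{tail} and $y$ the \emph{head} of this edge. Two vertices are \emph{neighbours} if there is an edge between them in some direction. The number of vertices of $G$ is $|G|$. For $A\subseteq V(G)$, let $N^+(A)$ be the set of vertices with an inneighbour in $A$, and let $\partial^+A:=N^+(A)\sm A$. Define $N^-(A)$ and $\partial^-A$ in the same way with directions reversed. We write $\alpha(A)$ for $\alpha(G[A])$.

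`Disjoint' means vertex-disjoint. A path may consist of a single vertex. A \emph{path partition} is a set of disjoint paths covering all vertices, and a \emph{$1$-factor} is a set of disjoint cycles covering all vertices. An \emph{antidirected path} is a sequence of distinct vertices joined by edges which point alternately forwards and backwards.

Logarithms are natural unless a base is shown, and the constants in $O(\cdot)$ are absolute. Reversing all edges changes neither $\alpha$ nor $\kappa$, so we may use each lemma in its reversed form.

\begin{proposition}\label{prop:ex}
For every $a\ge2$ there is an oriented graph $G$ with $\alpha(G)=a$ and $\kappa(G)=a-1$ which has no $1$-factor.
\end{proposition}

\begin{proof}
Replace the vertices of a directed triangle by independent sets of sizes $a$, $a$ and $a-1$, and each edge by all edges in the same direction between the corresponding sets. An induced subgraph meeting all three sets is strongly connected, so $\kappa(G)=a-1$. Every cycle meets the three sets in equally many vertices, so there is no $1$-factor.
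\end{proof}

\section{The Gallai--Milgram theorem and other tools}\label{sec:tools}

\subsection{Three classical results}

By Tur\'an's theorem, a graph with $N$ vertices and average degree at most $d$ has an independent set of size at least $N/(d+1)$. This gives the following.

\begin{fact}\label{fact:turan}
Let $\alpha(G)\le a$ and $A\subseteq V(G)$. If every vertex of $A$ has at most $t$ outneighbours in $A$, or every vertex of $A$ has at most $t$ inneighbours in $A$, then $|A|\le(2t+1)a$.
\end{fact}

Menger's theorem says that for any vertex sets $S,T$ of a digraph, either there are $s$ disjoint paths from $S$ to $T$, or some set of fewer than $s$ vertices meets all such paths. In an $s$-connected digraph the first alternative holds whenever $|S|,|T|\ge s$. If moreover $S$ and $T$ partition the vertex set, then there are $s$ disjoint edges from $S$ to $T$.

The Gallai--Milgram theorem~\cite{GM} says that every digraph $G$ has a partition into at most $\alpha(G)$ paths. We also need a known stronger form (see~\cite{Bondy}), and we include its short proof.

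\begin{lemma}\label{lem:GM}
Let $\mathcal P$ be a path partition of $G$ with $|\mathcal P|>\alpha(G)$. Then there is a path partition $\mathcal P'$ with $|\mathcal P'|=|\mathcal P|-1$ such that every initial vertex of $\mathcal P'$ is an initial vertex of $\mathcal P$, and every terminal vertex of $\mathcal P'$ is a terminal vertex of $\mathcal P$.
\end{lemma}

\begin{proof}
We use induction on $|G|$. There is an edge $uv$ between two terminal vertices. If $v$ forms a path by itself, append it to the path ending at $u$. Otherwise let $w$ be the predecessor of $v$, delete $v$ and apply induction. Only one terminal vertex is lost in this application, so $w$ or $u$ is terminal in the resulting partition. Append $v$ to $w$ if $w$ is terminal, and to $u$ otherwise.
\end{proof}

\subsection{Overview of the proofs}

Let $X,Y$ be vertex sets of the same size, not necessarily disjoint. An \emph{$X$-$Y$ forest} is a set of disjoint paths whose initial vertices form $X$ and whose terminal vertices form $Y$. Thus each vertex of $X\cap Y$ is a path by itself. Given a set $S$ disjoint from $X\cup Y$, we say that $(X,Y)$ \emph{absorbs} $S$ if for every $U\subseteq S$ there is an $X$-$Y$ forest with vertex set $X\cup Y\cup U$. If several pairs $(X_i,Y_i)$ absorb sets $S_i$ and the sets $X_i\cup Y_i\cup S_i$ are disjoint, then $(\bigcup X_i,\bigcup Y_i)$ absorbs $\bigcup S_i$.

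The main step towards Theorem~\ref{thm:main} is Lemma~\ref{lem:abs}, which uses no connectivity. It says that every digraph has a pair $(X,Y)$ of size $O(\alpha(\log n)^4)$ which absorbs all other vertices. Menger's theorem supplies paths back from $Y$ to $X$, and the vertices missed by these paths are absorbed. This gives a $1$-factor. We have no control over which ends are joined to which, so this $1$-factor may have many cycles. We therefore attach a structure called a merger to $Y$ beforehand. It has size $O(|Y|+\alpha)$ and can join up the cycles whatever they turn out to be.

For Theorem~\ref{thm:quad} we first delete as many vertices as we can while keeping a strong form of connectivity. The deleted vertices can be covered by $\alpha$ paths. What remains is close to a union of four acyclic digraphs, and so has small dominating sets. These give an absorbing pair of size $O(\alpha^2)$.

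Several ideas come from earlier work. K\"uhn, Lapinskas, Osthus and Patel~\cite{KLOP} and Pokrovskiy~\cite{Pok} combined dominating sets, the Gallai--Milgram theorem and disjoint linking paths in tournaments. Ai and Shi~\cite{AS} prescribe a connected skeleton before completing it to a $1$-factor. The absorbing method is due to R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS}, and our auxiliary digraph $\Gamma$ plays a role similar to Montgomery's robustly matchable templates~\cite{Mont}. Passing to a weak expander by an extremal choice goes back to Koml\'os and Szemer\'edi~\cite{KS}. The halving argument in Claim~\ref{cl:link} and the pruning in Claim~\ref{cl:route} are standard devices for expanders.

\section{Mergers}\label{sec:merge}

A \emph{switch} in $G$ is a pair of disjoint edges $xy,x'y'$ such that $xy'$ and $x'y$ are also edges of $G$. A \emph{merger} $F$ is a nonempty set of disjoint paths, each with at least one edge, together with a set of switches, such that
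\begin{itemize}
\item each switch consists of two edges of the paths, and no edge lies in two switches;
\item if we join two paths whenever they contain the two edges of one of the switches, we obtain a connected graph on the set of paths.
\end{itemize}

\begin{lemma}\label{lem:switch}
Suppose that a $1$-factor of $G$ contains the paths of a merger $F$, and that each of its cycles meets $F$. Then $G$ has a Hamilton cycle.
\end{lemma}

\begin{proof}
Consider the switches one at a time. If the edges $xy,x'y'$ of a switch lie on different cycles of the current $1$-factor, replace them by $xy',x'y$. This joins the two cycles and leaves the other switches intact. Vertices on a common cycle stay on a common cycle throughout. So at the end each path of $F$ has all its vertices on one cycle, and so does each switch. By connectedness, $V(F)$ lies on one cycle. Every cycle still meets $V(F)$, so there is only one cycle.
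\end{proof}

Let $u\ne v$ be vertices and let $U\subseteq V(G)$. A \emph{coupler} for $u,v$ in $U$ consists of two disjoint paths starting at $u$ and $v$ whose last edges form a switch, such that the paths have at most three vertices other than $u,v$, all in $U$. We say that $u,v$ are \emph{$U$-coupled} if they have a coupler in $U\sm Z$ for every set $Z$ of at most $15$ vertices. Two vertices which are not $U$-coupled cannot become coupled when $U$ shrinks.

\begin{lemma}\label{lem:couple}
Let $\alpha(G)\le a$, and let $u_1,\dots,u_{2a}$ be distinct vertices, each with at least $40a$ outneighbours in $U$. Then two of them are $U$-coupled.
\end{lemma}

\begin{proof}
Suppose not. For each pair $\{i,j\}$ fix a set $Z_{ij}$ of at most $15$ vertices such that $u_i,u_j$ have no coupler in $U\sm Z_{ij}$. Choose a set $A_i\subseteq N^+(u_i)\cap U$ of size $6a$ which avoids $u_1,\dots,u_{2a}$ and all the sets $Z_{ij}$ with $j\ne i$.

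Let $i\ne j$. If $y,y'$ were distinct vertices in $A_i\cap A_j$, then the edges $u_iy$ and $u_jy'$ would form a coupler. If some $x\in A_i$ had two outneighbours $y,y'\in A_j$, then the paths $u_ixy$ and $u_jy'$ would form a coupler. So at most $12a+1$ pairs in $A_i\times A_j$ consist of equal or neighbouring vertices.

Pick $x_i\in A_i$ uniformly and independently for all $i$. The expected number of pairs $\{i,j\}$ for which $x_i,x_j$ are equal or neighbours is at most $\binom{2a}{2}\frac{12a+1}{36a^2}<a$. Fix an outcome with fewer than $a$ such pairs and discard one index from each. This leaves an independent set of size more than $a$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:merger}
Let $\alpha(G)\le a$, and let $Y,Z$ be disjoint vertex sets with $\kappa(G)\ge200(|Y|+|Z|+a)$. Then $G-Z$ contains a merger with at most $70(|Y|+a)$ vertices in which every vertex of $Y$ is the initial vertex of a path.
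\end{lemma}

\begin{proof}
We build a merger $F$ in steps, and write $U:=V(G)\sm(V(F)\cup Y\cup Z)$ for the current set of unused vertices. We will always have $|V(F)|\le70(|Y|+a)$. So $G[U]$ will be $100a$-connected, and every vertex will have at least $100a$ in- and outneighbours in $U$.

We also keep a nonempty set $P$ of terminal vertices of $F$, each of which is $U$-coupled to at most one other vertex of $P$. Lemma~\ref{lem:couple} shows that $|P|<4a$. At the start, $F$ is a single edge outside $Y\cup Z$ and $P$ consists of its head.

Suppose that some $y\in Y$ is not yet in $F$. Let $A$ be the set of vertices of $U$ which are $U$-coupled to some vertex of $P$, and let $B:=U\sm A$. For $p\in P$, any vertex of $N^+(p)\cap U$ with at least $17$ outneighbours in $N^+(p)\cap U$ is $U$-coupled to $p$. So Fact~\ref{fact:turan} gives $|A|\ge100a-33a\ge6a$.

\medskip\noindent\textbf{Case 1.} $|B|<6a$.

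\smallskip\noindent
Then $y$ has an outneighbour $v\in A$, which is $U$-coupled to some $p\in P$. Add to $F$ the edge $yv$ and a coupler for $v,p$ in $U$, with its switch. This extends the path ending at $p$ and creates a new path starting at $y$. Remove $p$ from $P$. If $P$ becomes empty, put the last vertex of the extended path into it.

\medskip\noindent\textbf{Case 2.} $|B|\ge6a$.

\smallskip\noindent
There are $6a$ disjoint edges $b_iv_i$ with $b_i\in B$ and $v_i\in A$. A \emph{reversed coupler} consists of two paths \emph{ending} at given vertices, whose first edges form a switch. Applying the reversed form of Lemma~\ref{lem:couple} repeatedly, we find $2a$ disjoint reversed couplers. Each ends at two of the $b_i$, and its other vertices lie in $U$ and avoid all the $b_i$ and $v_i$. Choose one initial vertex from each of them. One more application gives a reversed coupler for two of the chosen vertices, using new vertices of $U$. At most $18a$ vertices of $U$ have to be avoided in any of these applications, so the degree condition of the lemma holds.

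The last coupler and the two which it extends form a merger $F'$ with at most $13$ vertices. Its four paths end at $b_1,\dots,b_4$, say. Let $p\in P$ be $U$-coupled to $v_1$. Add to $F$ the merger $F'$, the edge $b_1v_1$, and a coupler for $v_1,p$ in $U\sm V(F')$. The result is a merger. In $P$, replace $p$ by $b_2$ and $b_3$. These lie in $B$, so they are not coupled to any older vertex of $P$.

\medskip
Case~1 occurs at most $|Y|$ times and decreases $|P|$ by at most one. Case~2 increases $|P|$ by one, so it occurs at most $|Y|+4a$ times. Each step adds at most $17$ vertices, which justifies the bound on $|V(F)|$. Paths of $F$ are only ever extended at their terminal vertices, so the final merger is as required.
\end{proof}

The next statement is all that we need from this section.

\begin{corollary}\label{cor:close}
Let $\alpha(G)\le a$ and $X,Y\subseteq V_0\subseteq V(G)$, where $|X|=|Y|$ and $\kappa(G[V_0])\ge400(|X|+a)$. Suppose that for every $U\subseteq V_0\sm(X\cup Y)$ there is an $X$-$Y$ forest with vertex set $X\cup Y\cup U\cup(V(G)\sm V_0)$. Then $G$ has a Hamilton cycle.
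\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:merger} to $G[V_0]$ with $Z:=X\sm Y$ to obtain a merger $F$. Let $S$ be the set of its terminal vertices. Let $T$ consist of $X$ and the initial vertices of $F$ outside $Y$. Then $S$ and $T$ are disjoint and $|S|=|T|\le35(|X|+a)$.

Delete from $G[V_0]$ all vertices of $V(F)\cup X$ outside $S\cup T$. The remaining digraph is $|S|$-connected, so it contains an $S$-$T$ forest $\mathcal L$. Put $U:=V_0\sm(V(F)\cup V(\mathcal L))$, and let $\mathcal Q$ be the corresponding $X$-$Y$ forest. In the union of $F$, $\mathcal L$ and $\mathcal Q$, every vertex of $G$ has in- and outdegree one. Each path of $\mathcal L$ starts in $F$ and each path of $\mathcal Q$ ends in $F$. So every cycle of this $1$-factor meets $F$, and Lemma~\ref{lem:switch} applies.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Theorem~\ref{thm:main} follows at once from Corollary~\ref{cor:close}, with $V_0=V(G)$, and the next lemma.

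\begin{lemma}\label{lem:abs}
Let $n\ge3$, and let $G$ be a digraph with $|G|\le n$ and $\alpha(G)\le a$. Then there is a pair $(X,Y)$ with $|X\cup Y|=O(a(\log n)^4)$ which absorbs $V(G)\sm(X\cup Y)$.
\end{lemma}

\subsection{Passing to an expander}

Put $L:=\log n$. We call a digraph \emph{expanding} if, whenever $A$ and $B$ are disjoint vertex sets with no edge between them in either direction, at least $\min\{|A|,|B|\}/(2L)$ vertices lie outside $A\cup B$.

\begin{lemma}\label{lem:piece}
There is a constant $C_1$ with the following property. Let $G$ be an expanding digraph with $N\le n$ vertices, where $\alpha(G)\le a$ and $N\ge C_1aL^4$. Then there is a pair $(X,Y)$ which absorbs a set $S$, where $|X\cup Y|\le C_1aL^3$ and $|X\cup Y\cup S|\ge N/2$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:abs}, assuming Lemma~\ref{lem:piece}]
We remove sets of vertices from $G$ in steps. Let $H$ be the set of remaining vertices, and suppose that $|H|\ge eC_1aL^4$. Choose a nonempty set $W\subseteq H$ which maximises $|W|^{1-1/L}/\alpha(W)$. Since $|H|^{1/L}\le e$, we have
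\begin{equation}\label{eq:ratio}
\frac{|W|}{\alpha(W)}\ge\frac{|H|^{1-1/L}}{a}\ge\frac{|H|}{ea}\ge C_1L^4.
\end{equation}

We check that $G[W]$ is expanding. Let $A,B\subseteq W$ be disjoint and nonempty with no edges between them. Write $|A|=x|W|$ and $|B|=y|W|$, where $x\le y$. The choice of $W$ gives $\alpha(A)\ge x^{1-1/L}\alpha(W)$ and $\alpha(B)\ge y^{1-1/L}\alpha(W)$. As $\alpha(A)+\alpha(B)\le\alpha(W)$ and $x\le1/2$, we obtain
\[
1\ge x^{1-1/L}+y^{1-1/L}\ge2^{1/L}x+y\ge x+y+\frac{x}{2L},
\]
as required.

Apply Lemma~\ref{lem:piece} to $G[W]$ with $\alpha(W)$ in place of $a$, and remove $X\cup Y\cup S$ from $H$. If $r$ vertices are removed, then $r\ge|W|/2$. So by~(\ref{eq:ratio}),
\[
|X\cup Y|\le C_1\alpha(W)L^3\le2eC_1aL^3\cdot r/|H|.
\]
The sum of $r/|H|$ over all steps is at most $\sum_{j\le n}1/j\le2L$. So the union of the pairs found has size $O(aL^4)$. When the process stops, add the $O(aL^4)$ remaining vertices to both sets of this pair.
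\end{proof}

In the rest of this section we prove Lemma~\ref{lem:piece}. Put $\delta:=10^{-3}$. Let $K$ be a sufficiently large constant, and let $C_1$ be sufficiently large compared to $K$.

\subsection{Choosing a random matching}

For $J\subseteq V(G)$, let $\Lambda^+(J)$ be the set of vertices with fewer than $\delta N/(4a)$ outneighbours outside $N^+(J)$. Let $\Lambda^-(J)$ be the set of vertices with fewer than $\delta N/(4a)$ inneighbours outside $N^-(J)$. Let $\mathcal F$ consist of $V(G)$ and the sets $N^\pm(J)$ and $\Lambda^\pm(J)$ for all $J$ with $|J|\le32a$. Then $|\mathcal F|\le n^{50a}$.

\begin{claim}\label{cl:sample}
There are disjoint edges $x_1y_1,\dots,x_my_m$, where $KaL/2\le m\le2KaL$, such that for every $F\in\mathcal F$ the numbers $|\{i:x_i\in F\}|/m$ and $|\{i:y_i\in F\}|/m$ differ from $|F|/N$ by at most $\delta$.
\end{claim}

\begin{proof}
Partition $G$ into at most $a$ paths, and select each edge of these paths independently with probability $\rho:=KaL/N$. For any set $F$, the number of selected edges with tail in $F$ is binomial with mean between $\rho|F|-\rho a$ and $\rho|F|$. The same holds for heads. By Chernoff's inequality, each of these numbers deviates from its mean by more than $\delta\rho N/10$ with probability at most $2\exp(-\delta^2KaL/300)$. As $K$ is large, with probability more than $1/2$ there is no such deviation for any $F\in\mathcal F$.

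The expected number of pairs of selected edges sharing a vertex is at most $\rho^2N$. So we can fix an outcome with no large deviation and with at most $2\rho^2N$ such pairs. Discard both edges of each of these pairs. As $C_1$ is large, $4\rho^2N+\rho a\le\delta\rho N/10$. So all the counts are within $\delta\rho N/5$ of $\rho|F|$. This includes the count $m$ for $F=V(G)$, and the claim follows.
\end{proof}

\begin{claim}\label{cl:nbhd}
If $A\subseteq[m]$ and $|A|\ge4\delta m$, then both $N^+(\{x_i:i\in A\})$ and $N^-(\{y_i:i\in A\})$ have at least $\delta N$ vertices.
\end{claim}

\begin{proof}
Suppose that the first set is smaller than $\delta N$; the other case is symmetric. Starting from $J=\emptyset$, add vertices $x_i$ with $i\in A$ to $J$ for as long as this increases $|N^+(J)|$ by at least $\delta N/(4a)$. At the end $|J|\le4a$, and $x_i\in\Lambda^+(J)$ for all $i\in A$. By Fact~\ref{fact:turan} we have $|\Lambda^+(J)\sm N^+(J)|\le\delta N/2+a\le\delta N$. So $|\Lambda^+(J)|\le2\delta N$. Now Claim~\ref{cl:sample} gives $|A|\le3\delta m$, a contradiction.
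\end{proof}

\subsection{Finding links}

Put $\ell:=\lceil10^6L^2\rceil$. A \emph{link} from $i$ to $j$ is an antidirected path with at most $\ell$ edges which starts with an edge leaving $x_i$ and ends with an edge entering $y_j$. Let $Z$ be a set which contains all the $x_i$ and $y_i$ and satisfies
\begin{equation}\label{eq:Z}
|Z|+\ell a\le\frac{\delta N}{100L}.
\end{equation}
Call $i\in[m]$ \emph{good} if, for all but at most $4\delta m$ indices $j$, there is a link from $i$ to $j$ with no inner vertex in $Z$.

\begin{claim}\label{cl:link}
All but at most $4\delta m$ indices are good.
\end{claim}

\begin{proof}
For $A\subseteq[m]$, an \emph{$A$-path} is an antidirected path which starts with an edge leaving some $x_i$ with $i\in A$, and which has no other vertex in $Z$. Its last vertex is the head of its last edge if its length is odd, and the tail if its length is even. Let $R_t=R_t(A)$ be the set of last vertices of $A$-paths of length at most $t$. Let $D_t=D_t(A)$ be the set of vertices which are the last vertex of two such paths, one of odd and one of even length. We make three observations.

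\smallskip
(a) \emph{$|R_t\sm D_{t+1}|\le ta$.}

For $1\le s\le t$, let $I_s$ be the set of vertices in $R_t\sm D_{t+1}$ for which a shortest $A$-path ending there has length $s$. Suppose that $uv$ is an edge inside $I_s$. If $s$ is odd, take a shortest $A$-path ending at $v$. It avoids $u$, so we can extend it by the edge $uv$, which gives $u\in D_{s+1}$. If $s$ is even, we extend a shortest $A$-path ending at $u$ in the same way, which gives $v\in D_{s+1}$. Both are impossible. So each $I_s$ is independent, and (a) follows.

\smallskip
(b) \emph{Every neighbour $w\notin Z$ of a vertex $v\in D_t$ lies in $R_{t+1}$.}

One of the two paths ending at $v$ has the right parity to be continued by the edge between $v$ and $w$. Either this path already contains $w$, or it can be extended to $w$.

\smallskip
(c) \emph{Let $h:=2\lceil20L/\delta\rceil$. If $|R_t|\ge\delta N/4$ and $t+h\le\ell$, then $|R_{t+h}|\ge(1-\delta/4)N$.}

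Suppose that $s\le\ell$, that $|R_s|\ge\delta N/4$ and that $|R_{s+2}|\le(1-\delta/4)N$. By (b), there are no edges between the disjoint sets $D_{s+1}$ and $V(G)\sm(R_{s+2}\cup Z)$. By (a) and~(\ref{eq:Z}), both sets have at least $\delta N/5$ vertices. Since $G$ is expanding,
\[
|R_{s+2}|+|Z|-(|R_s|-\ell a)\ge\frac{\delta N}{10L}.
\]
Hence $|R_{s+2}|\ge|R_s|+\delta N/(20L)$. This cannot happen $h/2$ times in succession, which proves (c).

\smallskip
Now let $A$ be any set of at least $4\delta m$ indices. It is enough to show that $A$ contains a good index. By Claim~\ref{cl:nbhd} we have $|R_1(A)|\ge\delta N-|Z|\ge\delta N/4$, so (c) gives $|R_{1+h}(A)|\ge(1-\delta/4)N$. Split $A$ into two parts as evenly as possible. As $R_t(A'\cup A'')=R_t(A')\cup R_t(A'')$, one part $A'$ satisfies $|R_{1+h}(A')|\ge N/3$. So (c) gives $|R_{1+2h}(A')|\ge(1-\delta/4)N$.

After at most $\lceil\log_2m\rceil\le3L$ such halvings we reach an index $i\in A$ with $|R_t(\{i\})|\ge(1-\delta/4)N$, where $t\le1+4Lh\le\ell-2$. By (a) and~(\ref{eq:Z}) we have $|D_{t+1}(\{i\})|>(1-\delta)N$. By Claim~\ref{cl:nbhd}, every set of at least $4\delta m$ indices contains an index $j$ such that $y_j$ has an inneighbour in $D_{t+1}(\{i\})$. A path of even length ending at this inneighbour extends to a link from $i$ to $j$. So $i$ is good.
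\end{proof}

\subsection{Building the digraph $\Gamma$}

We now choose a family of links, which defines a digraph $\Gamma$ on $[m]$. Repeat the following $\lceil2m/\delta^2\rceil$ times. Let $Z$ consist of all the $x_i$ and $y_i$ and the vertices of the links chosen so far. Pick $(i,j)\in[m]^2$ uniformly at random. If $i\ne j$, if $ij$ is not yet an edge of $\Gamma$, and if there is a link from $i$ to $j$ with no inner vertex in $Z$, then choose such a link and add $ij$ to $\Gamma$.

Throughout this process $|Z|\le2m+\lceil2m/\delta^2\rceil\ell=O(KaL^3)$. Since $C_1$ is large and $N\ge C_1aL^4$, it follows that $|Z|\le C_1aL^3$ and that~(\ref{eq:Z}) holds.

Let $A,B\subseteq[m]$ be disjoint sets, each of size at least $5\delta m$. Suppose that there is no edge from $A$ to $B$ yet. By Claim~\ref{cl:link}, the next step creates one with probability at least $\delta^2$, whatever has happened before. Since $4^m(1-\delta^2)^{2m/\delta^2}<1$, we can fix an outcome such that
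\begin{equation}\label{eq:joined}
\text{$\Gamma$ has an edge from $A$ to $B$ for all disjoint $A,B$ with $|A|,|B|\ge5\delta m$.}
\end{equation}

\begin{claim}\label{cl:route}
There is a set $M\subseteq[m]$ with $|M|\ge(1-10\delta)m$ such that, for all $s$ and all $P,Q\subseteq M$ with $|P|,|Q|\ge2s$, there are $s$ disjoint paths from $P$ to $Q$ in $\Gamma$.
\end{claim}

\begin{proof}
Let $B^+$ be a largest set in $\Gamma$ with $|B^+|\le10\delta m$ and $|\partial^+B^+|\le|B^+|$. There is no edge from $B^+$ to the at least $(1-20\delta)m$ indices outside $B^+\cup\partial^+B^+$. So $|B^+|<5\delta m$ by~(\ref{eq:joined}). Define $B^-$ in the same way using $\partial^-$, and put $M:=[m]\sm(B^+\cup B^-)$.

Suppose that the claim fails for $P,Q$ and $s$. Then some set $T$ of fewer than $s$ indices meets all paths from $P$ to $Q$. In $\Gamma-T$, let $P^*$ be the set of indices which can be reached from $P\sm T$, and let $Q^*$ be the set of indices from which $Q\sm T$ can be reached. These sets are disjoint and there is no edge from $P^*$ to $Q^*$. By~(\ref{eq:joined}) and symmetry, we may assume that $|P^*|<5\delta m$. The set $B:=B^+\cup P^*$ now satisfies $|B^+|+s<|B|\le10\delta m$ and $|\partial^+B|\le|B^+|+s$. This contradicts the choice of $B^+$.
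\end{proof}

Let $X$ be the set of all tails, and $Y$ the set of all heads, of the edges $x_iy_i$ and the edges of the chosen links. The links are antidirected and have disjoint interiors which avoid the $x_i$ and $y_i$. So $X\cap Y=\emptyset$. Each link has odd length, so both the link and its interior have a perfect matching. The edges $x_iy_i$ and the matchings of the interiors form a perfect matching $\mathcal M$ from $X$ to $Y$. In particular $|X|=|Y|$. Also $|X\cup Y|\le C_1aL^3$.

\subsection{Choosing and absorbing the set $S$}

For $I\subseteq V(G)$, put
\[
\mathrm{In}(I):=\{i\in M:x_i\in N^-(I)\},\qquad
\mathrm{Out}(I):=\{j\in M:y_j\in N^+(I)\}.
\]
Take a maximal family of disjoint independent sets $I$ with $|\mathrm{In}(I)|<2|I|$, and let $F^-$ be its union. Define $F^+$ in the same way using $\mathrm{Out}$.

\begin{claim}\label{cl:hall}
$|F^-|,|F^+|\le N/4$.
\end{claim}

\begin{proof}
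By symmetry, it is enough to consider $F:=F^-$. Suppose that $|F|>N/4$. Choose each member of the family independently with probability $p:=8a/|F|$, and let $J$ be the union of the chosen members.

The vertices of $J$ with no outneighbour in $J$ form an independent set. For $u\in F$, the events $u\in J$ and $u\in N^-(J)$ are independent, because $u$ has no outneighbour in its own member of the family. Hence
\[
p\cdot\mathbb E|F\sm N^-(J)|=\mathbb E|J\sm N^-(J)|\le a,
\]
and so $\mathbb E|F\sm N^-(J)|\le|F|/8$. Also $\mathbb E|J|=8a$. By Markov's inequality, there is an outcome with $|J|\le32a$ and $|N^-(J)|\ge|F|/2\ge N/8$. Claims~\ref{cl:sample} and~\ref{cl:route} then give $|\mathrm{In}(J)|\ge(1/8-11\delta)m\ge m/10$. But summing over the chosen members gives $|\mathrm{In}(J)|\le2|J|\le64a<m/10$, a contradiction.
\end{proof}

Put $S:=V(G)\sm(F^-\cup F^+\cup X\cup Y)$, so that $|X\cup Y\cup S|\ge N/2$. It remains to show that $(X,Y)$ absorbs $S$.

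Let $I\subseteq S$ be independent. By the maximality of the two families, $\mathrm{In}(I)$ and $\mathrm{Out}(I)$ both have size at least $2|I|$. So Claim~\ref{cl:route} gives $|I|$ disjoint paths in $\Gamma$ from $\mathrm{Out}(I)$ to $\mathrm{In}(I)$. For each such path $j_0j_1\dots j_r$ we modify $\mathcal M$ as follows. Delete the edges $x_{j_t}y_{j_t}$ for $0\le t\le r$. For each $t<r$, replace the matching of the interior of the link from $j_t$ to $j_{t+1}$ by the perfect matching of the whole link. This uncovers exactly the two vertices $y_{j_0}$ and $x_{j_r}$. Altogether we obtain
\begin{equation}\label{eq:match}
\begin{minipage}{0.8\textwidth}
a matching of size $|X|-|I|$ from $X$ to $Y$ such that all uncovered vertices of $X$ lie in $N^-(I)$ and all uncovered vertices of $Y$ lie in $N^+(I)$.
\end{minipage}
\end{equation}

Now let $U\subseteq S$. Let $G'$ be the digraph on $X\cup U\cup Y$ formed by the edges of $G$ with tail in $X\cup U$ and head in $U\cup Y$. Consider an independent set $I'$ in $G'$, and put $I:=I'\cap U$. Then $I$ is independent in $G$. The set $I'$ contains at most one end of each edge of the matching in~(\ref{eq:match}), and none of the uncovered vertices of $X\cup Y$. So $|I'|\le(|X|-|I|)+|I|=|X|$.

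By the Gallai--Milgram theorem, $G'$ has a partition into at most $|X|$ paths. In $G'$ no edge enters $X$ and no edge leaves $Y$. So all vertices of $X$ are initial and all vertices of $Y$ are terminal, and the partition is an $X$-$Y$ forest. This completes the proof of Lemma~\ref{lem:piece}, and hence of Theorem~\ref{thm:main}.\qed

\section{Proof of Theorem~\ref{thm:quad}}\label{sec:quad}

\subsection{Two lemmas}

A \emph{source tree} is an oriented tree in which each vertex is labelled as a source or a sink, every edge goes from a source to a sink, and every sink has degree two. Deleting any one source $w$ from such a tree leaves a perfect matching: root the tree at $w$ and match each sink to its child. A \emph{sink tree} is defined by reversing all edges and exchanging the two labels.

\begin{lemma}\label{lem:tree}
Let $\alpha(G)\le a$, and let $W\ne\emptyset$ and $Z$ be disjoint vertex sets with $\kappa(G)\ge20(|W|+|Z|+a)$. Then $G-Z$ contains a source tree with at most $6(|W|+a)$ vertices in which all vertices of $W$ are sources.
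\end{lemma}

\begin{proof}
We grow a source tree $T$ from a single vertex of $W$, and write $U:=V(G)\sm(V(T)\cup W\cup Z)$. By the bound on the size of $T$, the digraph $G[U]$ will always be $10a$-connected, and every vertex will have at least $10a$ in- and outneighbours in $U$. Say that two vertices are \emph{joined} if, for every set $Z'$ of at most two vertices, there is an antidirected path of length two or four between them which has an edge leaving each of them and has its inner vertices in $U\sm Z'$. Vertices which are not joined remain so as $U$ shrinks.

We first show that among any $a+1$ vertices $u_i$ of $T$, two are joined. If not, fix a set $Z'$ witnessing this for each pair. Choose a set $A_i\subseteq N^+(u_i)\cap U$ of size $a+1$ which avoids the witnesses for the pairs containing $u_i$. The sets $A_i$ are disjoint, as otherwise there is a path of length two. Each $A_i$ contains an edge $z_iz_i'$. There is also an edge $z_iz_j$ with $i\ne j$. Then the path $u_i\to z_i'\leftarrow z_i\to z_j\leftarrow u_j$ gives a contradiction.

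Suppose that some $w\in W$ is not yet in $T$. Let $A$ be the set of vertices of $U$ which are joined to a source of $T$, and let $B:=U\sm A$. If $s$ is a source, then every vertex of $N^+(s)\cap U$ with at least three outneighbours in $N^+(s)\cap U$ lies in $A$. So $|A|\ge5a$ by Fact~\ref{fact:turan}.

If $|B|\le a$, choose an outneighbour $y\in U$ of $w$ and an inneighbour $v\in A$ of $y$. Add to $T$ the path $w\to y\leftarrow v$ and a path which joins $v$ to a source of $T$ and avoids $y$.

If $|B|>a$, take $a+1$ disjoint edges $b_iv_i$ from $B$ to $A$. There is an edge $v_iv_j$. Add to $T$ the path $b_j\to v_j\leftarrow v_i$ and a path which joins $v_i$ to a source of $T$ and avoids $b_j$ and $v_j$. The new source $b_j$ is not joined to any older source. So, by the second paragraph, this case occurs at most $a$ times.

Each step adds at most six vertices, and the lemma follows.
\end{proof}

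The second lemma says that the vertices lying in minimum separators span a digraph which is nearly acyclic.

\begin{lemma}\label{lem:tight}
Let $\alpha(G)\le a$, and let $R$ be a set of $k$ vertices such that $|\partial^-B|\ge k$ for all nonempty $B\subseteq V(G)\sm R$. Call such a set $B$ \emph{tight} if $|\partial^-B|=k$. Let $Q$ be the set of vertices outside $R$ which lie in $\partial^-B$ for some tight $B$. Put $\Delta:=2ak(2k+1)$. Then every nonempty $A\subseteq Q$ contains a vertex with at most $\Delta$ inneighbours in $A$, and a vertex with at most $\Delta$ outneighbours in $A$.
\end{lemma}

\begin{proof}
The function $|\partial^-B|=|B\cup N^-(B)|-|B|$ is submodular. So if two tight sets intersect, then their union and intersection are tight. We first show that, for every vertex set $D$,
\begin{equation}\label{eq:few}
\text{at most $\Delta/2$ vertices of $D$ lie in $\partial^-B$ for some tight $B$ disjoint from $D$.}
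\end{equation}
It is enough to consider the maximal tight sets disjoint from $D$. These are pairwise disjoint. Pick a vertex from each of them. Every picked vertex has at most $k$ inneighbours among the others. So by Fact~\ref{fact:turan} there are at most $(2k+1)a$ of these sets, which proves~(\ref{eq:few}).

As $V(G)\sm R$ is tight, every $u\notin R$ lies in a unique minimal tight set $T(u)$. Note that $v\in T(u)$ implies $T(v)\subseteq T(u)$. Partition $A$ into classes according to the set $T(u)$. Suppose that $v$ lies in a class $D$, and that $v\in\partial^-B$ with $B$ tight. Then $B$ is disjoint from $D$, since $u\in B\cap D$ would give $v\in T(u)\subseteq B$. So~(\ref{eq:few}) shows that every class has at most $\Delta/2$ vertices. Order the classes so that $|T(u)|$ is nondecreasing. Then $T(u)$ contains no vertex from a class later than that of $u$.

Let $u$ lie in the first class. Each inneighbour of $u$ in $A$ lies in the same class or in $\partial^-T(u)$. So there are at most $\Delta/2+k\le\Delta$ of them.

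For the second assertion we may assume that $|A|>\Delta$. Let $D$ be the union of the shortest final segment of classes which has more than $\Delta/2$ vertices. Then $|D|\le\Delta$. If $v\in D$ has an outneighbour $u\in A\sm D$, then $T(u)$ is disjoint from $D$ and $v\in\partial^-T(u)$. So by~(\ref{eq:few}) some vertex of $D$ has no outneighbour in $A\sm D$.
\end{proof}

\subsection{Deleting the inessential vertices}

Let $a:=\alpha(G)$ and $k:=C_2a^2$, where $C_2$ is a sufficiently large integer. We suppose that $\kappa(G)\ge2k$ and show that $G$ has a Hamilton cycle.

Fix disjoint sets $R_1,R_2$ of $k$ vertices each. Call a set $V'\supseteq R_1\cup R_2$ \emph{rich} if, in $G[V']$, we have $|\partial^-B|\ge k$ and $|\partial^+B|\ge k$ for $i=1,2$ and all nonempty $B\subseteq V'\sm R_i$. The set $V(G)$ is rich, since a smaller boundary would separate $B$ from a vertex of $R_i$. Delete vertices $v_1,v_2,\dots,v_r$ outside $R_1\cup R_2$ one at a time, for as long as the remaining set stays rich. Let $V_0$ be the final set and put $G_0:=G[V_0]$.

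\begin{claim}\label{cl:conn}
$\kappa(G_0)\ge k/2$.
\end{claim}

\begin{proof}
Let $Z\subseteq V_0$ with $|Z|<k/2$, and let $u,v\in V_0\sm Z$. Let $B$ be the set of vertices which can be reached from $u$ in $G_0-Z$. If $B\sm R_i$ is nonempty, then $\partial^+(B\sm R_i)\subseteq(B\cap R_i)\cup Z$, and so $|B\cap R_i|>k/2$. This applies to some $i$, because $u$ is not in both $R_1$ and $R_2$. But then $B\sm R_{3-i}$ is nonempty, so it applies to both values of $i$. Thus $u$ can reach more than half of $R_1$. In the same way, $v$ can be reached from more than half of $R_1$. So $G_0-Z$ has a path from $u$ to $v$.
\end{proof}

\begin{claim}\label{cl:cover}
There are at most $a$ disjoint paths with their ends in $V_0$ whose interiors partition $V(G)\sm V_0$.
\end{claim}

\begin{proof}
Put $V_t:=V(G)\sm\{v_1,\dots,v_t\}$ for $1\le t\le r$. Taking $B=\{v_t\}$ in the definition of richness shows that $v_t$ has at least $k\ge2a+2$ in- and outneighbours in $V_t$.

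By induction on $t$, we partition $\{v_1,\dots,v_t\}$ into at most $a$ paths. We also reserve an inneighbour in $V_t$ for each initial vertex and an outneighbour in $V_t$ for each terminal vertex, so that all reserved vertices are distinct.

If $v_t$ is currently reserved, attach it to the corresponding end of the corresponding path, and reserve a new neighbour for it. Otherwise make $v_t$ a path by itself and reserve two new neighbours for it. If there are now $a+1$ paths, apply Lemma~\ref{lem:GM} to $G[\{v_1,\dots,v_t\}]$. No new initial or terminal vertices appear, so the remaining ones can keep their reserved neighbours, and we release the other two.

At the end all reserved vertices lie in $V_0$, and we attach them to their paths.
\end{proof}

Let $X_0$ and $Y_0$ be the sets of initial and terminal vertices of these paths.

\subsection{Absorbing the remaining vertices}

Let $v\in V_0\sm(R_1\cup R_2)$. The set $V_0\sm\{v\}$ is not rich. So there are $i\in\{1,2\}$, a sign $\pm$ and a nonempty set $B\subseteq V_0\sm R_i$ such that, in $G_0$, we have $|\partial^\pm B|=k$ and $v\in\partial^\pm B$. Partition $V_0\sm(R_1\cup R_2)$ into four sets $Q_1,\dots,Q_4$ according to one such choice of $i$ and the sign. By Lemma~\ref{lem:tight} or its reversed form, every nonempty subset of any $Q_c$ contains a vertex of indegree at most $\Delta$ and a vertex of outdegree at most $\Delta$ within that subset.

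This gives small dominating sets. Given $A\subseteq Q_c$, choose a vertex $w$ with at most $\Delta$ inneighbours in $A$. Remove $w$ and all its neighbours from $A$, and repeat until nothing is left. The chosen vertices form an independent set. Doing this for $c=1,\dots,4$ proves the following.
\begin{equation}\label{eq:dom}
\begin{minipage}{0.8\textwidth}
Every set $A\subseteq V_0\sm(R_1\cup R_2)$ has a subset $W$ with $|W|\le4a$ such that all but at most $4a\Delta$ vertices of $A\sm W$ have an inneighbour in $W$. The same holds with `outneighbour' in place of `inneighbour'.
\end{minipage}
\end{equation}

We call the vertices of $X_0\cup Y_0$ \emph{used}. For $j=1,\dots,a$ in turn, we do the following in $G_0$, and declare every vertex to be used as soon as it is chosen.
\begin{itemize}
\item Choose an edge $r_js_j$ between unused vertices.
\item Apply the first part of~(\ref{eq:dom}) to the unused vertices outside $R_1\cup R_2$ to obtain a set $W_j^+$. Then apply the second part in the same way to obtain a set $W_j^-$. Call the at most $8a\Delta$ vertices which fail in one of these two applications \emph{exceptional}.
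\item Use Lemma~\ref{lem:tree} to find a source tree $T_j^+$ whose sources include $W_j^+\cup\{r_j\}$, and then a sink tree $T_j^-$ whose sinks include $W_j^-\cup\{s_j\}$. Each tree avoids all other used vertices.
\end{itemize}
Each tree has $O(a)$ vertices, so only $O(a^2)$ vertices are ever used. By Claim~\ref{cl:conn}, and as $C_2$ is large, all these choices are possible.

Let $X_1$ be the set of all sources and $Y_1$ the set of all sinks of these $2a$ trees. Let $E$ be the set of unused vertices which are exceptional or lie in $R_1\cup R_2$. Let $S$ be the set of all other unused vertices of $V_0$. Every vertex of $S$ has an inneighbour in each $W_j^+$ and an outneighbour in each $W_j^-$.

We check that $(X_1,Y_1)$ absorbs $S$. Given $U\subseteq S$, partition $G[U]$ into paths $P_1,\dots,P_q$ with $q\le a$. For $j\le q$, extend $P_j$ backwards to a vertex $w_j\in W_j^+$ and forwards to a vertex $w_j'\in W_j^-$. For $j>q$, put $w_j:=r_j$ and $w_j':=s_j$, and take the edge $r_js_j$ instead. Adding perfect matchings of $T_j^+-w_j$ and $T_j^--w_j'$ for all $j$ gives an $X_1$-$Y_1$ forest with vertex set $X_1\cup Y_1\cup U$.

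Finally, $|E|\le2k+8a^2\Delta\le k^4$. Apply Lemma~\ref{lem:abs} to $G[E]$ with $n:=k^4$. This gives a pair $(X_2,Y_2)$ of subsets of $E$ which absorbs the rest of $E$ and has size $O(a(\log k)^4)=O(a\sqrt k)$.

Put $X:=X_0\cup X_1\cup X_2$ and $Y:=Y_0\cup Y_1\cup Y_2$. Using the paths of Claim~\ref{cl:cover}, we see that for every $U\subseteq V_0\sm(X\cup Y)$ there is an $X$-$Y$ forest with vertex set $X\cup Y\cup U\cup(V(G)\sm V_0)$. Moreover,
\[
|X|+a=O(a^2+a\sqrt k)=O(k/\sqrt{C_2}).
\]
As $C_2$ is large, Claim~\ref{cl:conn} gives $\kappa(G_0)\ge400(|X|+a)$. So $G$ has a Hamilton cycle by Corollary~\ref{cor:close}. This completes the proof of Theorem~\ref{thm:quad}.\qed

\end{document}
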